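\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[ruled,linesnumbered,noend]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\dn}{\mathrm{down}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\EMD}{EMD}
\DeclareMathOperator{\lab}{lab}

\title{Online Matching in General Metrics:\\ Below the Squared Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online metric matching, requests are assigned on arrival to $n$ servers in a
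metric space, and the goal is a small total distance. The best known randomized
competitive ratio for general metrics has been $O(\log^2 n)$ since 2007. We give
an $O(\log^{3/2} n\log\log n)$-competitive algorithm. Thus matching does not
share the squared-logarithmic lower bound of $k$-server and metrical task
systems. The algorithm uses a tree embedding, but it also keeps balls of the
original metric and searches among the clusters that these balls meet. One
telescoping sum pays for both the distortion of the tree and this search. The
best known lower bound remains $\Omega(\log n)$.
\end{abstract}

\section{Introduction}

In \emph{online metric matching}, $n$ servers lie at known points of a metric
space. Requests arrive one at a time, and each must be matched immediately and
permanently to an unused server. The total distance is compared with the cost
$\OPT$ of the best offline matching. Kalyanasundaram and Pruhs~\cite{KP} and
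Khuller, Mitchell and Vazirani~\cite{KMV} introduced the problem and showed that
the optimal deterministic ratio is $2n-1$.

Randomization helps exponentially. Meyerson, Nanavati and Poplawski~\cite{MNP}
obtained ratio $O(\log^3 n)$ through probabilistic tree
embeddings~\cite{Bartal,FRT}. Bansal, Buchbinder, Gupta and Naor~\cite{BBGN}
improved this to $O(\log^2 n)$, and the uniform metric gives a lower bound of
$\Omega(\log n)$. To our knowledge, neither bound has been improved since.

One logarithm in~\cite{BBGN} is the distortion of the embedding, and the other is
the competitive ratio on the tree. Each is optimal on its own. For two related
problems, a squared logarithm has turned out to be the right answer: Bubeck,
Coester and Rabani~\cite{BCR} proved such lower bounds for metrical task systems
and for $k$-server, and matching upper bounds appear in~\cite{BCLL}
and~\cite{OpenAI}. Whether $\log^2 n$ is also optimal for matching has remained
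open.

\subsection{Our Results}

We show that it is not, by a polynomial margin in $\log n$.

\begin{theorem}[Online Metric Matching; see Theorem~\ref{thm:main} and
Appendix~\ref{app:norm}]\label{thm:intro}
There is a randomized online algorithm that, for $n$ servers in any metric space
and any request sequence fixed in advance, has expected cost
$O(\log^{3/2} n\log\log n)\cdot\OPT$.
\end{theorem}

The bound has no additive term and does not depend on the aspect ratio. We do not
determine the optimal ratio, and in particular whether $O(\log n)$ is achievable
remains open. We make no claim about running time.

\subsection{Technical Contributions}

\paragraph{Locality of Tree Embeddings.}
Our use of balls resembles an idea of Goranci, Jiang, Kiss, Kong, Qian and
Szilagyi~\cite{GJK}, developed for dynamic and parallel tree embedding. They
replace a metric ball by the parts of a bounded decomposition that it meets. The
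number of these parts controls the work of their algorithm, and a telescoping sum
over the scales controls the distortion.

We use a similar replacement to control the \emph{uncertainty} of an online
algorithm. Searching among $k$ clusters of diameter $2^i$ costs about $2^i\ln k$.
If a ball of radius $\rho$ meets $k_i$ clusters at scale $2^i$, then
$\E\sum_i 2^i\ln k_i=O(\rho\log n)$ (Lemma~\ref{lem:local}). So an optimal edge
should cost one logarithm rather than two, provided that we know a small ball
around it. Two things are needed to exploit this: we must find such balls online,
and we must run many competing searches at once.

\subsubsection{Proof Overview: Finding the Balls}

Nothing reveals the optimal edges online. Instead we publish a list of balls,
called \emph{hints}, whose total radius is larger than $\OPT$ by a
polylogarithmic factor. A sublist of total radius $O(\OPT)$ covers the edges of
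some perfect matching, and each of its balls is published no later than the
corresponding request (Lemma~\ref{lem:hints}).

To find the hints, we simulate the algorithm of~\cite{BBGN} and publish balls
wherever it spends. For the analysis, we compare it with a matching that is
optimal for a slightly concave function of distance. Concavity forces the
simulated algorithm to spend near every long stretch of that matching.

\subsubsection{Proof Overview: Searching with Hints}

We use entropic projections onto the $k$-server polytope of Bubeck, Cohen, Lee,
Lee and M\k{a}dry~\cite{BCLLM}, in the discrete form of Buchbinder, Gupta,
Molinaro and Naor~\cite{BGMN}. Those algorithms give all locations the same prior
weight. Ours inserts a little weight at the clusters that each hint meets, in the
spirit of fixed share~\cite{HW}. The useless hints then cost only a factor of
$\log\log n$.

Projections lose a factor equal to the depth of the tree, which would restore the
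second logarithm. We therefore cut the levels into blocks of depth $D$, at a
random offset. Within a block we lose $D$. At a block boundary we search blindly
and lose $\log n$, but a given level is a boundary with probability only $1/D$. A
suitable choice of weights makes these losses add, giving $D+(\log n)/D$, and we
take $D\approx\sqrt{\log n}$.

\subsection{Related Work}

Better ratios are known for special metrics. Gupta and Lewi~\cite{GL} obtained
$O(\log n)$ for constant doubling dimension. On the line, Raghvendra~\cite{Rag}
obtained $O(\log n)$ deterministically, and Peserico and Scquizzato~\cite{PS}
proved a lower bound of $\Omega(\sqrt{\log n})$. Gor, Roy and
Varadarajan~\cite{GRV} recently studied hierarchically separated trees of bounded
arity. Other work changes the model, by allowing recourse~\cite{GKS} or by
assuming stochastic requests~\cite{FMV}.

Our decomposition is that of Calinescu, Karloff and Rabani~\cite{CKR}. The proof
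of Lemma~\ref{lem:local} extends the volume-ratio analyses of~\cite{FRT,MN}. The
rounding in Section~\ref{sec:round} follows the balanced rounding of Bansal,
Buchbinder, M\k{a}dry and Naor~\cite{BBMN}. We prove the versions that we need,
and the only result used as a black box is Fact~\ref{fact:bbgn}.

\section{Preliminaries}

\paragraph{Notations.}
We write $\log$ for $\log_2$, $H_n:=\sum_{i\le n}1/i$, and $x^+:=\max(x,0)$. The
servers form a set $S$, the requests are $r_1,r_2,\dots$, and
$B(x,\rho):=\{y\in S:\dist(x,y)\le\rho\}$. For multisets $X,Y$ of equal size,
$\EMD(X,Y)$ is the minimum cost of a perfect matching between them.

\paragraph{Assumptions and Parameters.}
Let $n\ge4$. An instance is \emph{normalized} if $|S|\le n$, distinct servers are
at distance between $1$ and $n^2$, and there are $|S|$ requests, each located at
a server. Appendix~\ref{app:norm} reduces the general problem to this case. We
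set
\[
h:=\lceil\log(1+\ln n)\rceil,\qquad \Gamma:=2^h\ge H_n,\qquad
D:=\lceil\sqrt{\log n}\rceil+h+2,\qquad \epsilon:=(\log n)^{-4}.
\]

\begin{fact}[\cite{BBGN}]\label{fact:bbgn}
There is a randomized online matching algorithm whose expected cost, in any
metric with at most $n$ servers and on any fixed request sequence, is
$O(\log^2 n)\cdot\OPT$.
\end{fact}

\paragraph{Tree Embedding.}
For every integer $i$, independently choose a uniformly random order of $S$ and a
radius $R_i$ uniform in $[2^i/4,2^i/2]$. Let $\lab_i(x)$ be the first point of
$B(x,R_i)$ in this order. Two points are in the same \emph{level-$i$ cluster} if
their labels agree at all levels $j\ge i$. The clusters are nested, and a
level-$i$ cluster has diameter at most $2^i$. Clusters at negative levels are
singletons. At levels $i\ge m:=\lceil\log(4n^2)\rceil$ the only cluster is $S$.
For a ball $B$, let $k_i(B)$ be the number of level-$i$ clusters that meet $B$.

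\paragraph{Two Standard Tools.}
The first tool removes reassignments. Consider sites with integer capacities in a
pseudometric, and requests located at sites.

\begin{lemma}[Lazy assignment]\label{lem:lazy}
Suppose we are given online multisets $Y_0=\emptyset,Y_1,\dots$ of sites that
respect the capacities, with $|Y_t|=t$. Then we can assign the requests online
and permanently, within the capacities, at total cost at most
$\sum_t\EMD(Y_{t-1}+r_t,Y_t)$. A request leaves its own site only if that site is
full.
\end{lemma}
\begin{proof}
Let $R$ be the multiset of sites used before time $t$. We have
$\EMD(R+r_t,Y_t)\le\EMD(R,Y_{t-1})+\EMD(Y_{t-1}+r_t,Y_t)$. If the site $r_t$ is
not full, let $s:=r_t$. Otherwise $R+r_t$ has more copies of $r_t$ than $Y_t$
does. An optimal matching that leaves the common part in place then sends a copy
of $r_t$ to a site $s$ that has more copies in $Y_t$ than in $R$, so $s$ is not
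full. In both cases $\dist(r_t,s)+\EMD(R+s,Y_t)\le\EMD(R+r_t,Y_t)$. Assign $r_t$
to $s$, and sum over $t$.
\end{proof}

The second tool is the usual algorithm for the uniform metric (see~\cite{MNP}).

\begin{lemma}[Guests]\label{lem:guest}
Let $U\subseteq S$, and fix a sequence of at most $|U|$ requests. Some are
\emph{hosts}, and each host comes with a proposed server in $U$, no server being
proposed twice. The other $G$ requests are \emph{guests}. We can match all of
them into $U$ online so that, in expectation, at most $GH_n$ hosts do not get
their proposed server.
\end{lemma}
\begin{proof}
Order $U$ at random. A host takes its proposed server if it is unused. Every
other request takes the first unused server. Let $F$ be the set of servers not
proposed so far, and let $g$ be the number of guests so far. By induction, the
used servers are those outside $F$ and the first $g$ servers of $F$. So the next
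host fails with probability $g/|F|\le G/|F|$. Each host decreases $|F|$ by one.
\end{proof}

\section{Online Matching via Hints}

This section presents Algorithm~\ref{alg:main} and proves the following
guarantee.

\begin{theorem}\label{thm:main}
On normalized instances, Algorithm~\ref{alg:main} has expected cost
$O(\log^{3/2}n\log\log n)\cdot(\OPT+1)$.
\end{theorem}

The proof rests on three lemmas. The first two are proved in
Sections~\ref{sec:local} and~\ref{sec:hints}.

\begin{lemma}[Locality]\label{lem:local}
Every fixed ball $B=B(x,\rho)$ with $x\in S$ satisfies
$\E\sum_{i\in\mathbb Z}2^i\ln k_i(B)\le80\rho\ln n$.
\end{lemma}

\begin{lemma}[Hints]\label{lem:hints}
There is a randomized online procedure that, on seeing each request, publishes
finitely many balls centered in $S$, called \emph{hints}, with the following
properties. Copies of a ball count as different hints.
\begin{enumerate}
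\item The expected total radius of all hints is $O(\log^4 n)\cdot\OPT$.
\item For every outcome, there are a perfect matching $M^*$ and distinct hints
$B_t$, one for each $t$ with $M^*(t)\ne r_t$, of total radius at most $18\,\OPT$.
The hint $B_t$ contains $r_t$ and $M^*(t)$, and is published at time $t$ or
earlier.
\end{enumerate}
\end{lemma}

\paragraph{Blocks.}
Choose $L_0$ uniformly from $\{-D,\dots,-1\}$. The \emph{boundary levels} are
$L_b:=L_0+bD$ for $b=0,1,\dots$, up to the first one that is at least $m$. Two
consecutive boundary levels $L<L'$ define a \emph{block}, whose \emph{layers} are
the levels in
\[
\Lambda:=\{L\}\cup\{L+h+1,\dots,L'\}.
\]
The \emph{block tree} has one node for each cluster in each layer, arranged by
inclusion, and an extra root above layer $L'$. Its leaves, the level-$L$
clusters, are called \emph{buckets}. The edge above a node in layer $i$ has a
length $d_i$ and a weight $w_i$:
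\[
d_i=w_i=\Gamma2^i\quad\text{for }i\in\{L,L'\},\qquad\qquad
d_i=2^i,\quad w_i=D2^i\quad\text{otherwise.}
\]
If $i^+$ is the layer just above $i$, then
\begin{equation}\label{eq:layers}
d_{i^+}\ge2d_i\quad\text{and}\quad 2^{i^+}=2d_i.\qquad\text{Moreover,}\quad
\sum_{i\in\Lambda}d_i/w_i\le3 .
\end{equation}
Each block has a \emph{router}, which assigns requests to buckets and pays the
distance in the block tree under the lengths $d_i$. Section~\ref{sec:router}
proves the following.

\begin{lemma}[Router]\label{lem:router}
Fix the clusters, the hints and a block. There is a randomized online router that
assigns at most $|c|$ requests to each bucket $c$, and sends a request away from
its own bucket only if that bucket is full. Its expected cost is $O(\Psi+1)$,
where
\[
\Psi:=\sum_{i\in\Lambda}w_i\Bigl(\ \sum_{t:\,k_i(B_t)>1}\ln\frac{k_i(B_t)}{\epsilon}
\;+\;\epsilon\cdot\bigl|\{\text{hints }B:k_i(B)>1\}\bigr|\Bigr).
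\]
\end{lemma}

For every cluster $v$ at a boundary level, we define an online algorithm $A_v$
that matches the first $|v|$ requests located in $v$ to servers of $v$. At level
$L_0$ the clusters are singletons, so $A_v$ is trivial and has no cost. All
routers and all the algorithms $A_v$ are simulated side by side.

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{Online matching on a normalized instance}\label{alg:main}
Sample the clusters and $L_0$, and run the hint procedure, all independently\;
Run the router of every block on the whole request sequence\;
\For{each block $L<L'$, from the bottom up, and each level-$L'$ cluster $v$}{
  \tcc{definition of $A_v$, on the first $|v|$ requests in $v$}
  In each bucket $c\subseteq v$, apply Lemma~\ref{lem:guest}. The hosts are the
  requests of $c$ routed to $c$, with the servers proposed by $A_c$. The guests
  are the other requests of $v$ routed to $c$\label{line:inner}\;
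  Apply Lemma~\ref{lem:guest} in $v$. The hosts are the requests of
  Line~\ref{line:inner}, with the servers obtained there. The guests are the
  requests routed out of $v$\label{line:outer}\;
}
Match each request as $A_S$ does at the last boundary level\;
\end{algorithm}

Each application of Lemma~\ref{lem:guest} uses fresh randomness. The hosts in a
bucket $c$ form a prefix of the requests located in $c$, because a request is
sent away only once $c$ is full. This prefix has length at most $|c|$, so $A_c$
does propose servers for them.

\subsection{Proof of Theorem~\ref{thm:main}: Cost of Algorithm~\ref{alg:main}}

\paragraph{Part I: Cost of One Block.}
A host that misses its proposed server pays an extra amount of at most the
diameter of the cluster. By Lemma~\ref{lem:guest}, we may charge these amounts to
the guests.

Consider a guest of Line~\ref{line:inner}. Let $i<L'$ be the highest layer that
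separates its own bucket from its assigned bucket. Its distance to its server is
at most $2^{i^+}=2d_i$, and it is charged $2^LH_n\le d_i$. The router pays at
least $2d_i$ for it. A guest of Line~\ref{line:outer} accounts for at most
$2^{L'}(1+H_n)\le2d_{L'}$, and the router pays at least this much. Hence
\[
\E\sum_{v\text{ at level }L'}\cost(A_v)\le
\E\sum_{c\text{ at level }L}\cost(A_c)+2\,\E[\cost(\text{router})].
\]
There are $O(\log n)$ blocks. Summing over them and using
Lemma~\ref{lem:router}, the expected cost of the algorithm is
$O(\E\sum_b\Psi_b+\log n)$, where $\Psi_b$ is the value of $\Psi$ for block $b$.

\paragraph{Part II: Summing over Levels.}
Let $W_i$ be the sum of the weights $w_i$ over the blocks that have $i$ as a
layer. Then $W_i\le2\Gamma2^i$ if $i$ is a boundary level, and $W_i\le D2^i$
otherwise. The first case has probability at most $1/D$, so
\[
\E[W_i]\le(D+2\Gamma/D)\,2^i=O(\sqrt{\log n})\cdot2^i .
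\]
For $k\ge2$ we have $\ln(k/\epsilon)\le(1+\log(1/\epsilon))\ln k$ and
$1\le2\ln k$. Therefore
\[
\sum_b\Psi_b\le\sum_iW_i\Bigl((1+\log(1/\epsilon))\sum_t\ln k_i(B_t)
+2\epsilon\sum_{\text{hints }B}\ln k_i(B)\Bigr).
\]

\paragraph{Concluding Theorem~\ref{thm:main}.}
The offset $L_0$, the clusters and the hints are independent. The choice of the
$B_t$ depends only on the input and on the run of the hint procedure. So
Lemmas~\ref{lem:local} and~\ref{lem:hints} give
\[
\E\sum_b\Psi_b\le O(\sqrt{\log n})\cdot80\ln n\cdot
\bigl(O(\log\log n)+\epsilon\cdot O(\log^4n)\bigr)\cdot\OPT,
\]
which is $O(\log^{3/2}n\log\log n)\cdot\OPT$. \qed

\subsection{Proof of Lemma~\ref{lem:local}: Clusters Met by a Ball}\label{sec:local}

Assume $\rho>0$, and let $\kappa_j$ be the number of values that $\lab_j$ takes
on $B$. Then $k_i(B)\le\prod_{j\ge i}\kappa_j$, and so
$\sum_i2^i\ln k_i(B)\le2\sum_j2^j\ln\kappa_j$. Since $\kappa_j\le n$, the levels
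with $2^j<8\rho$ contribute at most $16\rho\ln n$ to the last sum.

Now let $2^j\ge8\rho$ and condition on $R_j=R$. Put $I:=B(x,R-\rho)$ and
$J:=B(x,R+\rho)$. Every $y\in B$ satisfies $I\subseteq B(y,R)\subseteq J$. Its
label is thus either the first point of $I$, or a point of $J\setminus I$ that
precedes all of $I$. It follows that
\[
\E[\kappa_j\mid R]\le1+\frac{|J|-|I|}{|I|+1}\le\frac{|J|}{|I|}.
\]
Let $\gamma(s):=\ln|B(x,s)|$, which is nondecreasing with values in $[0,\ln n]$.
By Jensen's inequality,
\[
\E\ln\kappa_j\le\frac4{2^j}\int_{2^j/4}^{2^j/2}
\bigl(\gamma(R+\rho)-\gamma(R-\rho)\bigr)\,dR
\le\frac{8\rho}{2^j}\bigl(\gamma(2^j)-\gamma(2^{j-3})\bigr).
\]
After multiplication by $2^j$, these bounds telescope to at most $24\rho\ln n$.
The total is at most $2(16+24)\rho\ln n$. \qed

\subsection{Proof of Lemma~\ref{lem:hints}: Constructing the Hints}\label{sec:hints}

\paragraph{The Procedure.}
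Simulate the algorithm of Fact~\ref{fact:bbgn}, and let $N$ be its matching. Put
$K:=18\log n$. The \emph{scales} are the powers of two in $[1,2n^3]$. At time
$t$, publish $B(r_t,\dist(r_t,N(t)))$. Then do the following separately for each
scale $\rho$.
\begin{itemize}
\item Give request $t$ a \emph{credit} of $\dist(r_t,N(t))$.
\item Let $U$ be the total unspent credit of the requests so far that lie in
$B(r_t,2\rho)$. If $U\ge\rho/(8K)$, publish $\lceil16KU/\rho\rceil$ copies of
$B(r_t,4\rho)$ and mark all this credit as spent.
\end{itemize}
The number of copies is at most $24KU/\rho$. So the hints of one scale have total
radius at most $96K\cost(N)$. There are $O(\log n)$ scales, and
Fact~\ref{fact:bbgn} gives the first property.

\paragraph{A Concave Optimum.}
Let $\alpha:=1/(3\log n)$ and $f(x):=x^{1-\alpha}$. The function $f$ is
increasing and subadditive, and $x/2\le f(x)\le x$ for $x\in\{0\}\cup[1,n^3]$.
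Let $M$ be a perfect matching that minimizes $\sum_tf(\dist(r_t,M(t)))$. Then
$\cost(M)\le2\,\OPT$.

The union of $M$ and $N$ splits into cycles. Fix one, and list its requests as
$j_1,\dots,j_k$, so that $M(j_{i+1})=N(j_i)$ cyclically and $j_k$ arrives last.
Let $m_i$ and $g_i$ be the lengths of the $M$-edge and the $N$-edge of $j_i$.
Extend the indices periodically, and write $m[a,b]:=\sum_{i=a}^bm_i$ and
$g[a,b]:=\sum_{i=a}^bg_i$. Switching the whole cycle to $N$ does not improve $M$,
so
\begin{equation}\label{eq:cycle}
g[1,k]\ge m[1,k]/2 .
\end{equation}
We also claim that for $a\le b<a+k$,
\begin{equation}\label{eq:stretch}
g[a,b-1]\ge\Bigl(m[a,b]-\max_{a\le i\le b}m_i\Bigr)\Big/K .
\end{equation}
Let $\mu:=m[a,b]$, which we may assume is positive. Match $j_a,\dots,j_{b-1}$ as
in $N$, and match $j_b$ to $M(j_a)$. The last edge has length at most
$\mu+g[a,b-1]$. This change does not improve $M$, so
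$\sum_{i=a}^bf(m_i)\le f(\mu)+2g[a,b-1]$. On the other hand,
\[
\sum_{i=a}^bf(m_i)-f(\mu)=\sum_{a\le i\le b:\ m_i>0}m_i(m_i^{-\alpha}-\mu^{-\alpha}).
\]
Every term is nonnegative. Apart from one largest $m_i$, all satisfy
$m_i\le\mu/2$, and their terms are at least
$m_i\mu^{-\alpha}(2^\alpha-1)\ge m_i\alpha/3$. Since $K=6/\alpha$, this
proves~\eqref{eq:stretch}.

\paragraph{Defining $M^*$.}
We cut $[1,k]$ into \emph{segments}, starting with $a=1$. Let $e\ge a$ be the
least index with $g[a,e]\ge m[a,e]/(2K)$. By~\eqref{eq:cycle}, $e<a+k$. Let
$b\in[a,e]$ be the index of the request that arrives last among $j_a,\dots,j_e$.
If $e\ge k$ then $b=k$, so $b\le k$ in all cases. The next segment is $[a,b]$,
and unless $b=k$ we continue from $b+1$.

In $M^*$, the requests $j_a,\dots,j_{b-1}$ are matched as in $N$, and $j_b$ is
matched to $M(j_a)$. This permutes the $M$-partners of the segment, so $M^*$ is a
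perfect matching. Let $\mu:=m[a,b]$. By the minimality of $e$,
\begin{equation}\label{eq:small}
g[a,b-1]\le\mu/(2K).
\end{equation}
Each of $j_a,\dots,j_{b-1}$ uses the first hint published at its own arrival. If
$\mu=0$, then $e=b=a$, and the edge of $j_b$ has length zero. It remains to find
a hint for $j_b$ when $\mu>0$.

\paragraph{Windows.}
Let $z\ge b$ be the least index with $g[a,z]\ge\mu/(2K)$, and note that $z\le e$.
Call $[a,z]$ the \emph{window} of the segment and $[b+1,z]$ its \emph{tail}. No
request of the window arrives after $j_b$.

By~\eqref{eq:small} and the choice of $z$, we have $g[a,z-1]\le\mu/(2K)$.
So~\eqref{eq:stretch} gives $m[a,z]-\max_{a\le i\le z}m_i\le\mu/2$. If the
maximum were attained in the tail, the left side would be at least $\mu$. Hence
it is attained in $[a,b]$, and
\[
m[b+1,z]\le\mu/2 .
\]
Consequently, the server $M(j_a)$ and all requests of the window are within
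distance $m[a,z]+g[a,z-1]\le2\mu$ of each other.

Assign the segment to the scale $\rho$ with $\rho/2<\mu\le\rho$. Tails of the
same scale are disjoint. Indeed, if two of them overlapped, one would contain the
whole segment of the other. That segment has $m$-length more than $\rho/2$, while
the tail has $m$-length at most $\rho/2$. So a request lies in at most two
windows of scale $\rho$.

\paragraph{Concluding Lemma~\ref{lem:hints}.}
Fix a scale $\rho$. A window of this scale has credit at least
$\mu/(2K)>\rho/(4K)$, and it lies in the ball of radius $2\rho$ around $r_{j_b}$.
Just after $j_b$ is processed, that ball has less than $\rho/(8K)$ unspent
credit. So at least $\rho/(8K)$ of the window's credit has been spent by then.

Call a hint \emph{suitable} for the window if it was published in a step that
spent some of this credit, no later than the arrival of $j_b$. Its center is
within $2\rho$ of a request of the window, so it contains both $r_{j_b}$ and
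$M(j_a)$.

Take any $p$ windows of scale $\rho$, possibly from different cycles. The steps
that published their suitable hints spent a total of at least
$\frac12p\rho/(8K)$, and so they published at least $p$ hints. By Hall's theorem,
the windows can be given distinct suitable hints. The hints used by a segment
have total radius at most $4\rho+\mu/(2K)\le9\mu$. Summing over all segments
gives $9\cost(M)\le18\,\OPT$. \qed

\section{Routing in a Block}\label{sec:router}

This section proves Lemma~\ref{lem:router}. We first compute a fractional
capacity for each node of the block tree, and then keep an integral assignment
within these capacities.

\begin{lemma}\label{lem:frac}
One can compute online numbers $X_u^t\ge0$, for all nodes $u$ and times $t\ge0$,
such that:
\begin{enumerate}
\item $X^t_{\rt}=t$, every bucket $c$ has $X_c^t\le|c|$, and every internal node
$u$ has $X^t_u\le\sum_{v\text{ child of }u}X^t_v$;
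\item with $\delta_u^t:=X_u^{t-1}+\ind[r_t\in u]-X_u^t$, every layer $i$ satisfies
$\sum_t\sum_{u\text{ in layer }i}(\delta_u^t)^+\le2(\Psi+1)/w_i$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:frac}: Fractional Capacities}

\paragraph{Atoms.}
Each node $u$ stores $|u|$ numbers $x_{u,1}\ge x_{u,2}\ge\cdots$, called its
\emph{atoms}. At time $t$, the root has $t$ atoms equal to $1$ and $|S|-t$ atoms
equal to $0$, and these are treated as constants. All other atoms are positive.
They start at a common value $\eta\le1$ with $\eta|S|\sum_iw_i\le1$. We let
$X_u^t$ be the sum of the atoms of $u$ at the end of step $t$.

For an internal node $u$, let $C(u)$ be the set of atoms of its children. As
in~\cite{BCLLM,BGMN}, a vector $y$ indexed by atoms is \emph{feasible} if
\begin{equation}\label{eq:poly}
\sum_{q>|T|}y_{u,q}\le\sum_{\sigma\in C(u)\setminus T}y_\sigma
\qquad\text{for all internal $u$ and all }T\subseteq C(u).
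\end{equation}
We write $w_\sigma$ for the weight of the layer of a non-root atom $\sigma$.

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{Step $t$ of the fractional router}\label{alg:frac}
Add an atom of value $1$ to every non-root node that contains $r_t$\;
\For{each hint $B$ published at time $t$ and each layer $i$ with $k_i(B)>1$}{
  Add an atom of value $\epsilon/k_i(B)$ to each node of layer $i$ that meets $B$\;
}
Keep the $|u|$ largest atoms of each non-root node $u$, in sorted order. Update
the root, and call the resulting vector $x$\label{line:keep}\;
Let $x'\ge0$ be the feasible vector with the same root atoms that minimizes
$\sum_{\sigma\text{ non-root}}w_\sigma\bigl(x'_\sigma\ln(x'_\sigma/x_\sigma)-x'_\sigma+x_\sigma\bigr)$\label{line:proj}\;
Sort the atoms of $x'$ within each node, and store them\;
\end{algorithm}

\paragraph{Optimality Conditions.}
Setting all non-root atoms to $1$ gives a feasible vector, because $|C(u)|=|u|$.
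The objective has slope $-\infty$ at $0$, so the minimizer is positive on the
non-root atoms. Since the constraints are linear, there are multipliers
$\lambda_{u,T}\ge0$, supported on tight constraints, such that
\begin{equation}\label{eq:kkt}
w_\sigma\ln(x'_\sigma/x_\sigma)=\up_\sigma-\dn_\sigma
\qquad\text{for every non-root atom }\sigma .
\end{equation}
Here $\up_\sigma:=\sum_{T\not\ni\sigma}\lambda_{u,T}$ for $\sigma\in C(u)$, and
$\dn_{u,q}:=\sum_{|T|<q}\lambda_{u,T}$ for internal $u$. For the atoms of buckets,
$\dn_\sigma:=0$. Summing~\eqref{eq:poly} against the multipliers shows that for
every feasible $y$ and every internal $u$,
\begin{equation}\label{eq:sum}
\sum_qy_{u,q}\dn_{u,q}\le\sum_{\sigma\in C(u)}y_\sigma\up_\sigma,
\qquad\text{with equality for }y=x'.
\end{equation}
Let $P_t:=\sum_{q\le t}\dn_{\rt,q}$.

\paragraph{Verifying Item 1.}
We show that no atom ever exceeds $1$, by induction on time and then from the
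root down. If $\sigma\in C(u)$ has $x'_\sigma>x_\sigma$, then $\up_\sigma>0$. So
some constraint $(u,T)$ with $\sigma\notin T$ is tight. Comparing it with the
constraint $(u,T\cup\{\sigma\})$ gives $x'_\sigma\le x'_{u,|T|+1}\le1$. Hence
$X_c^t\le|c|$. The inequality for internal nodes is~\eqref{eq:poly} with
$T=\emptyset$. In particular, each layer has total mass at least $t$ after step
$t$.

\paragraph{Bounding $\sum_tP_t$.}
Let $Z_u(t)$ count the requests $j$ with $M^*(j)\in u$ such that
\begin{itemize}
\item $r_j\in u$ and $j\le t$, or
\item $r_j\notin u$ and $B_j$ has been published by time $t$.
\end{itemize}
Then $Z_u(t)\le|u|$ and $Z_{\rt}(t)=t$. A request counted at an internal node is
also counted at the child that contains $M^*(j)$, because $B_j$ is published by
time $j$. So $Z_u(t)\le\sum_{v\text{ child of }u}Z_v(t)$, and the vector
$z_{u,q}:=\ind[q\le Z_u(t)]$ is feasible. Define the potential
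\[
\Phi:=\sum_{\sigma\text{ non-root}}w_\sigma z_\sigma\ln(1/x_\sigma).
\]
It starts at $0$ and is always nonnegative.

Each increment of $Z_u$ comes with its own new atom at $u$. In the first case
above, this is the atom of value $1$ added for $r_j$. In the second case, $B_j$
contains $r_j\notin u$ and $M^*(j)\in u$. So $k_i(B_j)>1$ for the layer $i$ of
$u$, and $B_j$ adds an atom of value $\epsilon/k_i(B_j)$ at $u$. The largest
$Z_u(t)$ atoms contribute no more to $\Phi$ than the previously counted atoms
together with these new ones, and Line~\ref{line:keep} does not discard them.
Thus the total increase of $\Phi$ from adding atoms and updating $Z$ is at most
\[
\Psi_1:=\sum_{i\in\Lambda}w_i\sum_{j:\,k_i(B_j)>1}\ln\bigl(k_i(B_j)/\epsilon\bigr).
\]
By~\eqref{eq:kkt}, Line~\ref{line:proj} decreases $\Phi$ by
$\sum_{\sigma\text{ non-root}}z_\sigma(\up_\sigma-\dn_\sigma)$.
Summing~\eqref{eq:sum} with $y=z$ over all internal nodes shows that this is at
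least $P_t$. Sorting does not increase $\Phi$. Hence $\sum_tP_t\le\Psi_1$.

\paragraph{Verifying Item 2.}
Let $I_i$ be the initial mass of layer $i$ plus all the mass that hints add to
it. A hint with $k_i(B)>1$ adds exactly $\epsilon$, so
$\Psi_1+\sum_iw_iI_i\le\Psi+1$.

Let $G_i^t:=\sum_{\sigma\text{ in layer }i}(x'_\sigma-x_\sigma)$ be the mass that
layer $i$ gains in the projection of step $t$. The requests add mass $|S|$ to
each layer, and its final mass is at least $|S|$. Therefore
$\sum_tG_i^t\ge-I_i$.

Next, let $V_i^t:=\sum_{\sigma\text{ in layer }i}x'_\sigma\up_\sigma$. The
equality in~\eqref{eq:sum} gives $V_{L'}^t=P_t$. For a lower layer $i$, we
combine it with~\eqref{eq:kkt} and the inequality $a\ln(a/b)\ge a-b$ to get
\[
V_i^t=\sum_{\sigma\text{ in layer }i^+}x'_\sigma\dn_\sigma
=V_{i^+}^t-w_{i^+}\sum_{\sigma\text{ in layer }i^+}x'_\sigma\ln(x'_\sigma/x_\sigma)
\le V_{i^+}^t-w_{i^+}G_{i^+}^t .
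\]
Iterating and summing over time gives
$\sum_tV_i^t\le\sum_tP_t+\sum_jw_jI_j\le\Psi+1$ for every layer $i$. The same
inequality and~\eqref{eq:kkt} also give
$w_\sigma(x'_\sigma-x_\sigma)^+\le x'_\sigma\up_\sigma$. So the projections raise
the atoms of layer $i$ by at most $(\Psi+1)/w_i$ in total.

Finally, write $\delta^+=\delta+(-\delta)^+$, and sum over all times and all
nodes of layer $i$. The sum of the $\delta_u^t$ is at most the initial mass of
the layer, since its final mass is at least $|S|$. The sum of the
$(-\delta_u^t)^+$ is at most the mass added by hints plus the total rise in
projections. Altogether we get at most $I_i+(\Psi+1)/w_i\le2(\Psi+1)/w_i$. \qed

\subsection{Proof of Lemma~\ref{lem:router}: Rounding}\label{sec:round}

Fix a large integer $Q$. Define integer capacities from the bottom up:
$K_c^t:=\lceil QX_c^t\rceil$ for buckets, and
$K_u^t:=\min\{\lceil QX_u^t\rceil,\sum_{v\text{ child of }u}K_v^t\}$ for internal
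nodes. By Item 1 of Lemma~\ref{lem:frac}, $QX_u^t\le K_u^t<QX_u^t+1$ for all
nodes. Also $K_c^t\le Q|c|$ and $K_{\rt}^t=Qt$.

We keep $t$ tokens of each of $Q$ colors in the buckets, subject to two
invariants.
\begin{enumerate}
\item Each node $u$ contains at most $K_u^t$ tokens.
\item Each node is \emph{balanced}: its counts of any two colors differ by at
most one.
\end{enumerate}
Together they imply that a bucket $c$ has at most $|c|$ tokens of each color. At
time $t$ we add one token of each color to the bucket of $r_t$, which preserves
balance.

\paragraph{Restoring the Capacities.}
Process the layers from the top down. Suppose a node $u$ in layer $i$ is over
capacity. Its parent is not, so some sibling of $u$ is below capacity. An
internal node below capacity has a child below capacity, so we can descend from
that sibling to a bucket through such nodes. Transfer one token to this bucket
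from any nonempty bucket under $u$.

A transfer never pushes a node over capacity. So the number of transfers made for
$u$ at time $t$ is at most
$(K_u^{t-1}+Q\ind[r_t\in u]-K_u^t)^+\le Q(\delta_u^t)^+ +1$.

\paragraph{Preserving Balance.}
We show that each transfer can be carried out with total token movement
$O(d_i)$. Lift a token of a most frequent color from the source bucket, and call
it \emph{loose}. It travels along the tree path to the destination, and is
counted in the node where it currently sits and in that node's ancestors.

Suppose the loose token has color $\chi$ and sits at $v$. Suppose also that some
child of $v$ has more tokens of a color $\chi'$ than of $\chi$. Descend from this
child to a bucket through nodes with the same property, drop the loose token
there, and bring back a token of color $\chi'$ as the new loose token. We call
this an \emph{exchange}. It swaps the counts of $\chi$ and $\chi'$ in the nodes
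below $v$ that it visits, and it changes no other count. So it preserves balance
and all totals. We use exchanges as follows.
\begin{itemize}
\item \emph{Leaving an internal node $v$ upwards.} If $\chi$ is not a most
frequent color at $v$, let $\chi'$ be one. Some child has more of $\chi'$ than of
$\chi$, so we can exchange. A token of a most frequent color then leaves, and $v$
stays balanced.
\item \emph{Entering a child $v'$ from $v$.} If $\chi$ is not a least frequent
color in $v'$, let $\chi'$ be one. Counting $v'$ together with the loose token,
$\chi$ exceeds $\chi'$ by two. Since $v$ is balanced, another child has more of
$\chi'$ than of $\chi$, so we can exchange. A token of a least frequent color
then enters, and $v'$ stays balanced.
\end{itemize}
There is at most one exchange per edge of the path. By~\eqref{eq:layers}, edge
lengths at least halve going down, so the path and all exchanges have total
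length $O(d_i)$.

\paragraph{Concluding Lemma~\ref{lem:router}.}
Choose one color uniformly at random at the start, and let $Y_t$ be the multiset
of buckets of its tokens. Take $Q$ so large that the ``$+1$'' terms above, over
all nodes and times, contribute at most $1$ to the average movement of a color.
By Item 2 of Lemma~\ref{lem:frac} and~\eqref{eq:layers}, the expected movement of
the chosen color is
\[
O\Bigl(1+\sum_{i\in\Lambda}d_i\cdot\frac{\Psi+1}{w_i}\Bigr)=O(\Psi+1).
\]
Applying Lemma~\ref{lem:lazy} to the sequence $Y_t$, with the buckets as sites,
gives the router. \qed

\appendix
\section{Reduction to Normalized Instances}\label{app:norm}

We deduce Theorem~\ref{thm:intro} from Theorem~\ref{thm:main} by a standard
doubling argument. Let $\beta=O(\log^{3/2}n\log\log n)$ be the factor in
Theorem~\ref{thm:main}. That theorem also applies when there are fewer requests
than servers: appending requests at the servers that an optimal matching leaves
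unused does not increase $\OPT$.

First move each request to a nearest server. This moves the requests by at most
$\OPT$ in total and at most doubles the optimum. It thus suffices to handle
requests located at servers. Let $\OPT_t$ be the optimum for the first $t$
requests. It is nondecreasing in $t$ and known at time $t$.

For a number $G>0$, join two servers if their distance is at most $G$, and call
the connected components \emph{groups}. Within a group, give distinct servers
$x,y$ the new distance $1+(n/G)\dist(x,y)$. This is a metric, with distances in
$[1,n^2]$. If $\OPT_t\le G$, then an optimal matching of the first $t$ requests
stays within the groups, and its new cost is at most $2n$. Let \emph{run $G$}
apply Algorithm~\ref{alg:main} to each group separately, on the longest prefix of
requests with $\OPT_t\le G$. There are at most $n$ groups, so its expected cost
is at most $3\beta n$ in the new distances, and at most $3\beta G$ in the
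original ones.

While $\OPT_t=0$, let $Y_t$ be the set of servers of a zero-cost matching.
Afterwards, let $G$ be the least power of two with $G\ge\OPT_t$, and let $Y_t$ be
the set of servers that run $G$ uses for the first $t$ requests. When $G$
changes, $\EMD(Y_{t-1}+r_t,Y_t)$ is at most the cost of the old run plus the cost
so far of the new run. Hence $\sum_t\EMD(Y_{t-1}+r_t,Y_t)$ is at most twice the
total cost of the runs that are used. Their values of $G$ sum to at most
$4\,\OPT$, so this is $O(\beta)\cdot\OPT$ in expectation. Lemma~\ref{lem:lazy}
completes the proof. \qed

\begin{thebibliography}{99}\small
\bibitem{BBGN} N. Bansal, N. Buchbinder, A. Gupta, J. Naor. A randomized $O(\log^2k)$-competitive algorithm for metric bipartite matching. \emph{Algorithmica}, 2014. Preliminary version in ESA 2007.
\bibitem{BBMN} N. Bansal, N. Buchbinder, A. M\k{a}dry, J. Naor. A polylogarithmic-competitive algorithm for the $k$-server problem. \emph{J. ACM}, 2015.
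\bibitem{Bartal} Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
\bibitem{BCR} S. Bubeck, C. Coester, Y. Rabani. The randomized $k$-server conjecture is false! STOC 2023.
\bibitem{BCLL} S. Bubeck, M. Cohen, J. Lee, Y. T. Lee. Metrical task systems on trees via mirror descent and unfair gluing. SODA 2019.
\bibitem{BCLLM} S. Bubeck, M. Cohen, J. Lee, Y. T. Lee, A. M\k{a}dry. $k$-server via multiscale entropic regularization. STOC 2018.
\bibitem{BGMN} N. Buchbinder, A. Gupta, M. Molinaro, J. Naor. $k$-servers with a smile: online algorithms via projections. SODA 2019.
\bibitem{CKR} G. Calinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.}, 2004.
\bibitem{FMV} J. Fakcharoenphol, P. Manurangsi, P. Vajanopath. $O(1)$-competitive stochastic online metric matching in general metrics. arXiv:2611.39159, 2026.
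\bibitem{FRT} J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.}, 2004.
\bibitem{GRV} P. Gor, S. Roy, K. Varadarajan. Near-optimal online metric matching on $\Delta$-ary HSTs. arXiv:2609.25292, 2026.
\bibitem{GJK} G. Goranci, S. H.-C. Jiang, P. Kiss, Q. Kong, Y. Qian, E. Szilagyi. Tree embedding in high dimensions: dynamic and massively parallel. arXiv preprint, October 2025.
\bibitem{GL} A. Gupta, K. Lewi. The online metric matching problem for doubling metrics. ICALP 2012.
\bibitem{GKS} V. Gupta, R. Krishnaswamy, S. Sandeep. Permutation strikes back: the power of recourse in online metric matching. APPROX 2020.
\bibitem{HW} M. Herbster, M. Warmuth. Tracking the best expert. \emph{Machine Learning}, 1998.
\bibitem{KP} B. Kalyanasundaram, K. Pruhs. Online weighted matching. \emph{J. Algorithms}, 1993.
\bibitem{KMV} S. Khuller, S. Mitchell, V. Vazirani. On-line algorithms for weighted bipartite matching and stable marriages. \emph{Theor. Comput. Sci.}, 1994.
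\bibitem{MN} M. Mendel, A. Naor. Ramsey partitions and proximity data structures. \emph{J. Eur. Math. Soc.}, 2007.
\bibitem{MNP} A. Meyerson, A. Nanavati, L. Poplawski. Randomized online algorithms for minimum metric bipartite matching. SODA 2006.
\bibitem{OpenAI} OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, \url{github.com/openai/math}, September 2026.
\bibitem{PS} E. Peserico, M. Scquizzato. Matching on the line admits no $o(\sqrt{\log n})$-competitive algorithm. ICALP 2021.
\bibitem{Rag} S. Raghvendra. Optimal analysis of an online algorithm for the bipartite matching problem on a line. SoCG 2018.
\end{thebibliography}

\end{document}
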